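\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\length}{length}
\title[Nekrasov-Okounkov polynomials and Goldfeld's conjecture]{Non-vanishing of the Nekrasov-Okounkov polynomials and the even case of Goldfeld's conjecture in small level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The value $Q_n(-r-1)$ of the $n$-th Nekrasov-Okounkov polynomial is the coefficient of $q^n$ in $\prod_{m\ge1}(1-q^m)^r$. For odd $5\le r\le 23$ we determine the set of $n$ for which it vanishes, up to density zero. In particular, it is nonzero for almost all $n$ with $24n+r$ cubefree. We deduce this from the even case of Goldfeld's conjecture, which we prove for every newform of level $1$, $2$, $3$ or $6$ and any weight: almost all quadratic twists with root number $+1$ have nonzero central value.
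\end{abstract}
\maketitle

\section{Introduction}
Let $\mathcal H(\lambda)$ be the multiset of hook lengths of a partition $\lambda$. By the formula of Nekrasov and Okounkov \cite{NO}, the polynomials $Q_n(z)=\sum_{|\lambda|=n}\prod_{h\in\mathcal H(\lambda)}(1+z/h^2)$ satisfy
\begin{equation}
\sum_{n\ge0}Q_n(z)q^n=\prod_{m\ge1}(1-q^m)^{-z-1}.
\end{equation}
The first few factor as
$$Q_1(z)=z+1,\qquad Q_2(z)=\tfrac12(z+1)(z+4),\qquad Q_3(z)=\tfrac16(z+1)(z+2)(z+9).$$
Their integer zeros record the vanishing coefficients of powers of Dedekind's function $\eta$. For instance, Lehmer's conjecture says that $Q_n(-25)$ is never zero. This connection lies behind the conjectures of Heim and Neuhauser \cite{HN} on the zeros and coefficients of $Q_n$. Their unimodality conjecture holds for large $n$ by the work of Hong and Zhang \cite{HZ} and Zhang \cite{Zh}.

This paper concerns the integer zeros themselves. For even $r>0$, Serre \cite{Se} proved that $Q_n(-r-1)=0$ for almost all $n$ exactly when $r\in\{2,4,6,8,10,14,26\}$. The cases $r=1,3$ go back to Euler and Jacobi. For odd $r\ge5$ there are sporadic zeros, such as $Q_{53}(-16)=0$, and the computations of Heim, Neuhauser and Weisse \cite{HNW} suggest that they are very rare.

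Throughout, ``almost all'' refers to natural density. Put $N(n)=(24n+r)/\gcd(3,r)$. For odd $5\le r\le23$ the form $\sum_nQ_n(-r-1)q^{N(n)}$ is a Hecke eigenform of weight $r/2$. We write $\lambda_p$ for its $T(p^2)$-eigenvalue.

\begin{theorem}\label{thm:eta}
Let $r\ge5$ be odd.

(1) Suppose $r\le23$. For almost all $n$, we have $Q_n(-r-1)=0$ if and only if some prime $p$ with $\lambda_p=0$ divides $N(n)$ to an exact power congruent to $3$ modulo $4$. In particular, $Q_n(-r-1)\ne0$ for almost all $n$ with $N(n)$ cubefree.

(2) For every $r$ there is an $M$ with the following property. For almost all $n$ with $N(n)$ squarefree, $Q_{n'}(-r-1)\neq0$ for some $n'$ with $N(n')=m^2N(n)$ and $m\le M$.
\end{theorem}

\begin{remark}
Whether $\lambda_p$ ever vanishes is the analogue of Lehmer's question for a newform of weight $r-1$. By (1), the zeros have density zero exactly when it never does.
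\end{remark}

For squarefree $d\in\Z$, let $\chi_d$ be the character of $\Q(\sqrt d)$, and let $f_d$ be the twist of a newform $f$ by $\chi_d$. Theorem \ref{thm:eta} comes from the even case of Goldfeld's conjecture \cite{Go} for the following forms.

\begin{theorem}\label{thm:goldfeld}
Let $f$ be a newform of any weight $k$ on $\Gamma_0(N)$, where $N\mid6$. Then $L(f_d,k/2)\ne0$ for almost all squarefree $d$ such that $f_d$ has root number $+1$.
\end{theorem}

This includes $\Delta$ and every other eigenform of level one. Ono and Skinner \cite{OS} found $\gg X/\log X$ non-vanishing twists with $|d|\le X$ for any newform. Kohnen \cite{Ko} obtained a positive proportion for certain forms of level one. For elliptic curves, the even case of Goldfeld's conjecture follows from Smith's theorems on Selmer groups \cite{Sm1,Sm2} and the $2$-converse theorems of OpenAI \cite{OA} and of Burungale and Tian \cite{BT}. Our forms have weight at least $4$, their coefficient fields are unrestricted, and their residual representations at $2$ are trivial.

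Let $E/\Q_2$ be a finite extension containing the coefficients of $f$. Let $(\rho,V)$ be the Galois representation of $f$ over $E$, twisted so that $\det\rho$ is the cyclotomic character. Put $V_d=V\otimes\chi_d$ and $h(d)=\dim H^2(G_S,V_d)$. Here $G_S$ is the Galois group of the maximal extension of $\Q$ unramified outside a finite set $S$ containing the places that divide $6d\infty$. Theorem \ref{thm:goldfeld} is an immediate consequence of the next result.

\begin{theorem}\label{thm:main}
Let $f$ be as in Theorem \ref{thm:goldfeld}.

(1) We have $h(d)=0$ for almost all squarefree $d$.

(2) If $f_d$ has root number $+1$ and $h(d)=0$, then $L(f_d,k/2)\ne0$.
\end{theorem}

\begin{remark}
Part (1) rests on Smith's idea of varying many prime factors at once, so that the top difference is governed by a Frobenius element. We carry it out by Weyl differencing on a matrix of Fox derivatives, of the kind used in arithmetic topology \cite{Mo}. In part (2), the strategy of interpolating Kato's classes over a family of quadratic twists is that of \cite{OA,BT}. Reducing forms of half-integral weight modulo $2$ is an idea from \cite{OS}.
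\end{remark}

\section{Proof of Theorem \ref{thm:main}(1)}\label{sec:2}
We express $h(d)$ as the excess corank of a bilinear form, whose reduction is given by Legendre symbols. Lemma \ref{lem:generic} controls the null vectors of the reduction, and Lemma \ref{lem:visible} uses this to select one entry of the form. Lemma \ref{lem:box} then shows that a high $2$-adic digit of this entry is unbiased, which forces the corank to drop.

\subsection{A bilinear form}
Let $\cO$ be the ring of integers of $E$, with uniformizer $\pi$ and residue field $\F$. We normalize $\ord(2)=1$. Call a lattice $T\subset V$ \emph{admissible} if $(\sigma-1)T\subset2T$ for all $\sigma\in G_\Q$.

\begin{lemma}\label{lem:lattice}
An admissible lattice exists.
\end{lemma}
\begin{proof}
Let $Y/\Q$ classify elliptic curves with a basis of the $2$-torsion and a point of order $3$. It has genus $0$ and six cusps. The cusps are rational, since the two above each cusp of $X(2)$ have different widths. Hence $G_\Q$ acts trivially on $H^1(Y_{\overline\Q},\F_2)$.

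Let $\mathcal L$ be the $(k-2)$-th symmetric power of the $2$-adic Tate module of the universal curve. Then $\mathcal L/2$ is constant, so $G_\Q$ acts trivially on $H^1(Y_{\overline\Q},\mathcal L)/2\subset H^1(Y_{\overline\Q},\mathcal L/2)$. Triviality modulo $2$ passes to torsion-free quotients, saturated submodules and Tate twists. By Deligne \cite{De}, a Tate twist of $V$ is a subquotient of $H^1(Y_{\overline\Q},\mathcal L)\otimes E$.
\end{proof}

Quadratic twists preserve admissibility. After twisting $f$ by a positive or negative divisor of $6$, it suffices to treat $d=D\in\cC$, where $\cC$ is the set of positive squarefree integers in a fixed reduced class modulo $24$. We do so in Sections \ref{sec:2} and \ref{sec:3}. The \emph{type} of a prime is its residue modulo $24$.

We use some standard facts. The form $f$ has no complex multiplication. The representation $V$ is irreducible, so up to scaling it has finitely many stable lattices. For a finite order character $\psi$ and a prime $\ell$ we have $H^0(\Q_\ell,V\otimes\psi)=0$. This follows from local-global compatibility and Deligne's bound if $\ell$ is odd, and from the Hodge-Tate weights if $\ell=2$, because $k\ge4$. Duality and the Euler characteristic formulas give
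\begin{equation}\label{eq:dims}
H^1(\Q_\ell,V_D\otimes\psi)=0\ \ (\ell\neq2),\qquad \dim H^1(\Q_2,V_D)=2,\qquad \dim H^1(G_S,V_D)=h(D)+1.
\end{equation}

By Lemma \ref{lem:lattice}, $\rho$ factors through the maximal pro-$2$ quotient $\cG_S$ of $G_S$. Let $c$ be a complex conjugation, and let $\gamma$ satisfy $\gamma\sqrt2=-\sqrt2$. For each odd prime $\ell\in S$, choose a place above $\ell$, a generator $\tau_\ell$ of its inertia group, and a Frobenius element $\phi_\ell$. Let $F_S$ be the free pro-$2$ group on $c,\gamma$ and the $\tau_\ell$, and lift each $\phi_\ell$ to $F_S$ in any way. By \cite[Chapter 11]{Koch}, the map $F_S\to\cG_S$ is an isomorphism on Frattini quotients. Its kernel is normally generated by $c^2$ and the elements $\phi_\ell\tau_\ell\phi_\ell^{-1}\tau_\ell^{-\ell}$.

A cocycle $u$ on $F_S$ can take arbitrary values on the generators $g$, and $u(w)=\sum_g(\partial w/\partial g)u(g)$. The Fox derivatives $\partial w/\partial g\in\Z_2[[F_S]]$ are $\Z_2$-valued measures on $F_S$. A cocycle with values in a $\cG_S$-module descends to $\cG_S$ exactly when $(1+c)u(c)=0$ and
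\begin{equation}\label{eq:relation}
(1-\tau_\ell^\ell)u(\phi_\ell)+(\phi_\ell-1-\tau_\ell-\dots-\tau_\ell^{\ell-1})u(\tau_\ell)=0\qquad\text{for all odd }\ell\in S.
\end{equation}

For the rest of this section, $S$ consists of $\infty$ and all primes up to $X$. Let $\Sigma\subset F_S$ consist of $c,\phi_3,\tau_3$ and lifts of three generators of the local pro-$2$ Galois group at $2$. The values on $\Sigma$ of triples of local cocycles of $V_D$ at $\infty,3,2$ form a subspace $Z\subset V^\Sigma$. It depends only on $\cC$, and it has dimension $1+2+4$ by \eqref{eq:dims}.

Let $D=\ell_1\cdots\ell_s\le X$, with the primes in increasing order. We call $1,\dots,s$ \emph{positions}. Let $\mathcal U=V^{s+3}$ be the space of cocycles $F_S\to V_D$ that vanish at $\tau_\ell$ for all $\ell\nmid3D$, and write $u_i=u(\tau_{\ell_i})$. Let $\mathcal Y=Z^\perp\oplus(V^*)^s$, which has dimension $2s+5$. Define
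\begin{equation}\label{eq:form}
B_D(y,u)=\sum_{\sigma\in\Sigma}\ip{y_\sigma}{u(\sigma)}+\sum_{i=1}^s\ip{y_i}{u(\phi_{\ell_i})+\tfrac12(\phi_{\ell_i}-1)u_i}.
\end{equation}
Each $\tau_{\ell_i}$ acts by $-1$. By \eqref{eq:relation}, the right kernel of $B_D$ is therefore the space of Galois cocycles unramified outside $6D\infty$. It has dimension $h(D)+3$, so the left kernel has dimension $h(D)+2$.

Given an admissible $T$, call $u$ and $y$ \emph{integral} if their components lie in $T$ and $T^*$ respectively. Bars denote reduction modulo $\pi$. The map $A(\sigma)=\frac12(\rho(\sigma)-1)\bmod\pi$ is an additive homomorphism, so it factors through $(\Z/24)^\times$. Likewise $\bar u$ is a homomorphism. Thus $\bar u=u_0+\sum_j[\ell_j]\bar u_j$, where $[\ell]$ is $\chi_\ell$ written additively and $u_0$ factors through $(\Z/24)^\times$.

Let $R$ be the matrix over $\F_2$ with $(-1)^{R_{ij}}=(\ell_j/\ell_i)$ for $i\ne j$ and with zero row sums. Then $B_D$ reduces to
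\begin{equation}\label{eq:reduction}
\sum_{\sigma\in\Sigma}\ip{\bar y_\sigma}{\bar u(\sigma)}+\sum_i\Big\langle\bar y_i,\ u_0(\ell_i)+\sum_jR_{ij}\bar u_j+A(\ell_i)\bar u_i\Big\rangle.
\end{equation}
Put $(-1)^{\epsilon_i}=(-1/\ell_i)$. Quadratic reciprocity gives $R+R^{t}=\epsilon\epsilon^{t}+\operatorname{diag}(\epsilon)$. So if $\bar u$ and $\bar y$ are right and left null vectors of \eqref{eq:reduction}, then
\begin{equation}\label{eq:null}
\sum_jR_{ij}\bar u_j+A(\ell_i)\bar u_i\quad\text{and}\quad\sum_jR_{ij}\bar y_j+(A(\ell_i)^t+\epsilon_i)\bar y_i\quad\text{depend only on the type of }\ell_i.
\end{equation}
Suppose that every type occurs among the $\ell_i$. Then a right null vector is determined by its components $\bar u_i$. Also, a general $\bar u$ can take arbitrary values on $\Sigma$.

\subsection{Legendre symbols}
Call a subspace $W\subset\F_2^s$ \emph{stable} if it contains the all-ones vector $\mathbf 1$, has dimension at most $1+6[\F:\F_2]$, and satisfies $RW\subset W^+$. Here $W^+$ is spanned by the pointwise products of elements of $W$ with indicator functions of types. By \eqref{eq:null}, the $\F_2$-coordinates of any three null vectors, viewed as functions of the position, span a stable subspace together with $\mathbf1$.

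Put $L=\log\log X$ and $X_0=\exp((\log X)^\varepsilon)$, where $\varepsilon>0$ is small in terms of $\F$. Cut $(X_0,\infty)$ into intervals of ratio $1+(\log X)^{-2}$. An interval with left endpoint $x$ is \emph{low} if $\log\log x\in[0.1L,0.2L]$, and \emph{high} if $\log\log x\in[0.5L,0.6L]$.

A \emph{box} is the set of integers $d_0p_1\cdots p_{s'}$ in which $d_0$ is fixed and has no prime factor above $X_0$, and each $p_i$ runs over the primes of a fixed type in a fixed interval. The intervals must be distinct. We call the positions of the $p_i$ \emph{large}. The low and high positions fall into $16$ \emph{classes}, according to their type and to whether they are low or high.

By Tur\'an's variance bound, all but $o(X)$ of the $D\in\cC$ up to $X$ lie in boxes inside $[1,X]$ with $s\le2L$, with $\omega(d_0)\le2\varepsilon L$, and with at least $L/100$ positions in each class. We keep only these boxes. Fix an integer $t_0$. Call $D$ \emph{generic} if for every stable $W$ and every position $i$, each class contains at least $t_0$ positions $j$ with $x_j=x_i$ for all $x\in W$.

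\begin{lemma}\label{lem:generic}
All but $o(X)$ of these $D$ are generic. At most $O(X/n)+o(X)$ of them have more than $n$ stable subspaces, with an implied constant depending only on $\F$.
\end{lemma}
\begin{proof}
We use Heath-Brown's bound \cite[Lemma 4]{HB}. For bounded coefficients supported on odd squarefree $m\sim M$ and $n\sim N$, it gives $\sum a_mb_n(m/n)\ll MN\min(M,N)^{-1/32}$.

Call a squarefree $m>1$ prime to $6$ \emph{bad} if the mean of $(m/p)$, over the primes of some type in some interval below $X$, exceeds $(\log X)^{-2}$ in absolute value. By the Siegel-Walfisz theorem no $m\le(\log X)^{400}$ is bad. Heath-Brown's bound then gives $\sum_{m\le X\text{ bad}}1/m=o(1)$. So we may discard the boxes in which $d_0$ has a bad divisor.

In a remaining box, take one Legendre symbol for each pair of positions that contains a large position. We claim that these symbols are jointly uniform up to total variation $o(1)$. A Fourier coefficient involving a pair of large positions is $\ll(\log X)^{6}X_0^{-1/32}$, and there are $\exp(O(L^2))$ of these. The other nontrivial coefficients are products of means of $(m/p_i)$ with $m\mid d_0$. Their absolute values sum to at most $(1+2^{\omega(d_0)}(\log X)^{-2})^s-1=o(1)$. This proves the claim, and we now treat the symbols as uniform.

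Fix independent vectors $\mathbf1,x^1,\dots,x^w$ spanning $W$, and write $x_i\in\F_2^w$ for the values of $x^1,\dots,x^w$ at position $i$. Flipping the symbol of the pair $\{i,j\}$ changes $\sum_\nu(z^\nu)^tRx^\nu$ by $(z_i+z_j)\cdot(x_i+x_j)$. Suppose that $z$ is supported on large positions and that all these changes vanish. There are $w+1$ positions $j$ with affinely independent $x_j$, and the values $z_j$ there determine $z$. So there are $O(1)$ such $z$. As $|W^+|=O(1)$, it follows that $W$ is stable with probability $O(2^{-ws'})$. If the $w+1$ positions can be chosen large, the argument applies to all $z$ and gives $O(2^{-ws})$.

Call $(x^1,\dots,x^w)$ \emph{sparse} if some element of $\F_2^w$ occurs fewer than $t_0$ times in some class. There are at most $2^{ws}e^{-\kappa L}$ sparse tuples, with $\kappa=\kappa(\F)>0$. The expected number of stable sparse tuples is thus $O(2^{2\varepsilon wL}e^{-\kappa L})=o(1)$. The expected number of other stable tuples is $O(1)$. Markov's inequality finishes the proof.
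\end{proof}

\begin{lemma}\label{lem:visible}
Let $D$ be generic and $t\le t_0$. Let $B$ be a bilinear form on $\mathcal Y\times\mathcal U$ whose left kernel has dimension at least $3$. Suppose that $B\equiv B_D\pmod\pi$ on integral vectors, for every admissible lattice. Then there are an admissible $T$, integral vectors $y,u$ in the left and right kernels of $B$, a high position $b$, and distinct low positions $a,i_1,\dots,i_t$, such that $\bar y$ and $\bar u$ vanish at $i_1,\dots,i_t$ and
$$\ip{\bar y_b}{\bar u_a}\notin\{0,\ip{\bar y_a}{\bar u_b}\}.$$
\end{lemma}
\begin{proof}
Choose $y\ne0$ in the left kernel with $y_1=0$. Choose an admissible $T$ such that $y$ is integral and $T^*$ is minimal. The right kernel has dimension at least $4$. So it contains integral $u,u'$ with $u_1=u_1'=0$ and with independent reductions. By genericity, every value of $(\bar y_i,\bar u_i,\bar u_i')$, including $0$, occurs at least $t_0$ times in each class.

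We claim that the $\bar y_i$ span $T^*/\pi$. Suppose that they lie in a line $\mathfrak l$. If they all vanish, then \eqref{eq:reduction} gives $\bar y_\sigma=0$ for all $\sigma$, contradicting minimality. Otherwise, reduce \eqref{eq:null} modulo $\mathfrak l$ and compare with a position of the same type where $\bar y_i=0$. This shows that every $A(\ell)^t$ preserves $\mathfrak l$. Testing \eqref{eq:reduction} on homomorphisms with values in $\mathfrak l^\perp$ now gives $\bar y_\sigma\in\mathfrak l$. The preimage of $\mathfrak l$ in $T^*$ is dual to an admissible lattice and contains every component of $y$. This again contradicts minimality.

Suppose that $\ip{\bar y_j}{\bar u_i}$ is symmetric in $i$ and $j$. Since the $\bar y_j$ span, $\bar u_i=P\bar y_i$ for a symmetric $2\times2$ matrix $P$. Substitute this in \eqref{eq:null} and use genericity as before. We find $A(\ell_i)P+PA(\ell_i)^t+\epsilon_iP=0$ for all $i$.

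For the type $-1$ we have $\epsilon_i=1$, and $A(\ell_i)=A(c)=\operatorname{diag}(0,1)$ in a suitable basis. Hence the diagonal of $P$ vanishes, so $P$ lies in a fixed one-dimensional space. As $\bar u$ and $\bar u'$ are independent, the symmetry must fail for one of them, say for $\bar u$ at $(i,j)$. We may assume $\ip{\bar y_j}{\bar u_i}\ne0$. Now take $a$ and $b$ with the same values as $i$ and $j$, and take $i_1,\dots,i_t$ with value $0$.
\end{proof}

\subsection{A mean value of Fox derivatives}
Let $1\le t\le t_0$. Let each of $P_0,\dots,P_t,P$ be the set of primes of one type in one interval. The first $t+1$ intervals are low and distinct, and the last is high. Given $p_i,p_i'\in P_i$ and $w\in F_S$, let $\beta(w)\in\F_2$ be the mass, modulo $2$, that the measure $\partial w/\partial\tau_{p_0}+\partial w/\partial\tau_{p_0'}$ gives to
$$\{g\in F_S:\chi_{p_i}(g)\ne\chi_{p_i'}(g)\text{ for }1\le i\le t\}.$$

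\begin{lemma}\label{lem:box}
For large $X$, the elements $\tau_\ell$ and the lifts $\phi_\ell$ can be chosen so that, for all such $t$ and all such sets,
$$\E_{p_0,p_0',\dots,p_t,p_t'}\Big|\E_{p\in P}(-1)^{\beta(\phi_p)}\Big|^2\le\exp(-(\log X)^{1/11}).$$
\end{lemma}
\begin{proof}
Conjugate the pairs $(\tau_\ell,\phi_\ell)$ in $\cG_S$ by independent Haar random elements. Then choose the lifts of the $\phi_\ell$ independently and uniformly. There are only $(\log X)^{O(t_0)}$ choices of sets. So it suffices to bound the expectation of the left side by $O(\exp(-\frac12(\log X)^{1/10}))$. Terms with some $p_i=p_i'$ contribute this much at most, as do the diagonal terms of the square.

Fix distinct $p_0,p_0',\dots,p_t,p_t'$, and condition on their inertia generators. The characters $\chi_{p_ip_i'}$ with $i\ge1$ define a map $F_S\to H=\{\pm1\}^t$. Together with $\partial/\partial\tau_{p_0}+\partial/\partial\tau_{p_0'}$, it defines a surjective homomorphism $F_S\to\mathcal W=\F_2[H]\rtimes H$. The function $\beta$ is one coordinate on $\mathcal W$. The element $\xi=\sum_{g\in H}g\in\F_2[H]$ is central and lies in the commutator subgroup. Multiplication by $\xi$ changes $\beta$.

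Let $\mathcal W'$ be the quotient of $\mathcal W$ by the image of $\ker(F_S\to\cG_S)$. All other $\tau_\ell$ map to $1$ in $\mathcal W$. Hence $\mathcal W'=\Gal(K/\Q)$ for a field $K$ unramified outside $2\infty\prod p_ip_i'$, and this identification depends only on the choices on which we conditioned. For $p\in P$, the images of the $\phi_p$ in $\mathcal W$ are independent. Each is uniform on the preimage of the Frobenius class of $p$ in $\mathcal W'$.

The expectation of $(-1)^{\beta(\phi_p)}$ is therefore $\Psi(\mathrm{Frob}_p)$, where $\Psi$ is a class function with $|\Psi|\le1$ and $\Psi(g\xi)=-\Psi(g)$. Its product with the indicator of a type is a bounded combination of irreducible characters $\psi$ of the $2$-group $\Gal(K(\zeta_{24})/\Q)$, all of degree at least $2$.

Irreducible characters of $2$-groups are monomial, so their Artin $L$-functions are Hecke $L$-functions. In particular $L(s,\psi)^2$ divides the zeta function of $K(\zeta_{24})$. That zeta function has at most one zero, counted with multiplicity, in the classical zero-free region. So $L(s,\psi)$ has none there.

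The field has bounded degree, and the logarithm of its discriminant is $O((\log X)^{1/5})$. For $\log x\ge(\log X)^{1/2}$, the prime number theorem \cite[Theorem 5.13]{IK} gives $\sum_{p\le x}\psi(\mathrm{Frob}_p)\ll x\exp(-\kappa\sqrt{\log x})$ with $\kappa=\kappa(t_0)>0$. This is more than we need.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(1)}
Fix an admissible $T_0$. Choose an integer $C\ge1$ such that every admissible $T$ can be scaled to satisfy $2^{C-1}T\subset T_0\subset T$. Fix $n$ and $J$, put $t_0=2JC$, and make the choices of Lemma \ref{lem:box}. Let $\mathcal D$ be the set of generic $D$ in our boxes with at most $n$ stable subspaces.

With respect to $T_0$, the form $B_D$ has $2s+5$ elementary divisors. Let $h_t(D)+2$ be the number of them that are divisible by $2^t$. Then $h_1(D)\ge h_2(D)\ge\dots\ge h(D)$. For $D\in\mathcal D$ the reduction has $O(n)$ right null vectors, so $h_1(D)=O(n)$. We claim that for $t=2C,4C,\dots,2JC$,
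\begin{equation}\label{eq:drop}
\#\{D\in\mathcal D:h_{t+C}(D)<h_{t-C}(D)\}\ge\tfrac12\#\{D\in\mathcal D:h_t(D)\ge1\}-o(X).
\end{equation}
Summing over $t$ gives $\#\{D\in\mathcal D:h(D)\ge1\}\le O(nX/J)+o(X)$. Letting $J$ and then $n$ tend to infinity proves the theorem, by Lemma \ref{lem:generic}.

To prove \eqref{eq:drop}, divide each box into \emph{cells} by fixing
\begin{itemize}
\item[(i)] all signs $\chi_{\ell_j}(\phi_{\ell_i})$, and all $\rho(\phi_{\ell_i})$ modulo $2^{t+1}$;
\item[(ii)] all the matrices $(\rho\chi_D)(\partial w/\partial g)$ that occur in \eqref{eq:form}, modulo $2^t$.
\end{itemize}
There are $\exp(O(L^2))$ cells in a box. A cell determines $B_D$ modulo $2^t$, and whether $D\in\mathcal D$. Consider a cell in $\mathcal D$ with $h_t\ge1$. Put one of its forms in Smith normal form, and replace the elementary divisors divisible by $2^t$ with $0$. Lemma \ref{lem:visible} applies to the resulting form $B$. We take $T,y,u,a,b,i_1,\dots,i_t$ from that lemma.

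Suppose that $D$ lies in the cell and $h_{t+C}(D)=h_{t-C}(D)$. The nonzero elementary divisors of $B$ then have order less than $t-C$. So the Schur complement of the corresponding block of $B_D$ is congruent, modulo $2^{t+C}$, to the restriction of $B_D$ to the kernels of $B$. This Schur complement is divisible by $2^{t+C}$. Passing from $T_0$ to $T$, we obtain
\begin{equation}\label{eq:small}
B_D(y,u)\in2^{t+1}\cO.
\end{equation}
By Lemma \ref{lem:visible}, there is an additive character $e$ of $\cO/2^t\pi$ with $e(2^t\ip{y_b}{u_a})=-1$ and $e(2^t\ip{y_a}{u_b})=1$. We will show that
\begin{equation}\label{eq:weyl}
\big|\E_{D\in\text{box}}\mathbf1_{\text{cell}}(D)\,e(B_D(y,u))\big|\le\exp(-2^{-t-2}(\log X)^{1/11}).
\end{equation}
Then \eqref{eq:small} holds for at most half of the cell, up to an error that is negligible even when summed over all cells. This gives \eqref{eq:drop}.

Fix the primes outside the positions $I=\{a,b,i_1,\dots,i_t\}$. Expand the conditions (ii) as an average of additive characters. The conditions (i) involve at most two primes each. Given (i), each term $\ip{y_i}{\frac12(\phi_{\ell_i}-1)u_i}$ involves one prime. Since $|I|\ge3$, applying the Cauchy-Schwarz inequality once in each variable of $I$ removes all these factors. It replaces the remaining phase by its alternating sum over a cube, with two independent primes at each position of $I$.

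Each matrix in (ii) has the form
$$\int\rho(x)\prod_i\chi_{\ell_i}(x)\,d(\partial w/\partial g)(x).$$
The word $w$ depends on at most one position, and so does the generator $g$. Differencing at any other position introduces a factor $\chi_p(x)-\chi_{p'}(x)\in\{0,\pm2\}$. Hence every alternating sum is divisible by $2^t$, and the characters coming from (ii) disappear.

The alternating sum is divisible by $2^{t+1}$ unless $w=\phi_{\ell_i}$ and $g=\tau_{\ell_j}$ for distinct $i,j\in I$. In that case, as $T$ is admissible, the contribution to $B_D(y,u)$ is an integer multiple of $2^t\ip{y_i}{u_j}$ modulo $2^{t+1}$. The character $e$ kills it unless $(i,j)=(b,a)$. For that pair the multiple is $\beta(\phi_p)+\beta(\phi_{p'})$, where $p,p'$ are the two primes at position $b$. So the mean over cubes is the left side of Lemma \ref{lem:box}, and \eqref{eq:weyl} follows. \qed

\section{Proof of Theorem \ref{thm:main}(2)}\label{sec:3}
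The root number of $f_D$ is constant on $\cC$, and we now assume that it is $+1$. We fix an isomorphism $\mathbb C\cong\overline\Q_2$ compatible with $E$, and write $L(D)=L(f_D,k/2)$. Lemma \ref{lem:mu} attaches to Kato's class an index $\mu(D)$ which satisfies congruences as $D$ varies. Lemma \ref{lem:graph} gives a deletion-contraction rule for the square roots of the $L(D)$. Together they show in Lemma \ref{lem:finite} that $\mu(D)$ is always finite, and a parity argument completes the proof.

\subsection{The theorems of Waldspurger and Kato}
By \cite[Theorem B]{FH}, there is a $D_0>1$ in $\cC$ with $L(D_0)\ne0$. Waldspurger's theory (\cite{Wa80} and \cite[Th\'eor\`eme 1, Corollaire 2]{Wa81}) then provides a cusp form $\sum a(n)q^n$ with algebraic coefficients, of weight $(k+1)/2$, level $2^i3^j$ and character of order at most $2$. It is an eigenform of $T(p^2)$ for all $p\ge5$, and for some $\kappa\ne0$ it satisfies
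\begin{equation}\label{eq:wald}
a(D)^2=\kappa D^{(k-1)/2}L(D)\qquad(D\in\cC).
\end{equation}
We enlarge $E$ to contain the $a(n)$, and fix an admissible $T$.

Let $\Q_\infty$ be the cyclotomic $\Z_2$-extension of $\Q$. Put $\Lambda=\cO[[\Gal(\Q_\infty/\Q)]]$ and $\Lambda'=\Lambda[1/2]$. Let $\mathbf V_D=V_D\otimes\Lambda'$, with the tautological Galois action on $\Lambda'$. For a finite order character $\psi$ of $\Gal(\Q_\infty/\Q)$, we write $x(\psi)$ for the specialization of $x$ at $\psi$. The restrictions of all the $V_D$ to the decomposition group at $2$ coincide.

\begin{theorem}[Kato \cite{Ka}]\label{thm:kato}
There are classes $z_D\in H^1(G_S,\mathbf V_D)$, and linear forms $\lambda_\psi$ on $H^1(\Q_2,V_{D_0}\otimes\psi)$ with kernel $H^1_f$, with the following properties.

(1) The $\Lambda'$-module $H^1(G_S,\mathbf V_D)$ is free of rank one and independent of $S$. The number $\lambda_\psi(z_D(\psi))$ equals $L(f_D\otimes\psi,k/2)$ with the Euler factor at $2$ removed.

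(2) Let $z_{D,S}$ be $z_D$ times the product, over odd $\ell\in S$, of $\det(1-\ell^{-1}\phi_\ell)$ on the inertia invariants of $\mathbf V_D$. For each maximal ideal $\mathfrak p$ of $\Lambda'$,
$$\length H^2(G_S,\mathbf V_D)_{\mathfrak p}\le\length\big(H^1(G_S,\mathbf V_D)/\Lambda'z_{D,S}\big)_{\mathfrak p}<\infty.$$

(3) Let $H=\Gal(K/\Q)$, where $K$ is unramified outside $S$ and is generated by square roots of positive integers congruent to $1$ modulo $24$. There are $\nu\in\Lambda\setminus\pi\Lambda$ and a class in $H^1(G_S,T\otimes\chi_{D_0}\otimes\Lambda[H])$ whose image under each character $\chi_{D_0}\chi_D$ of $H$ is $\nu z_{D,S}$.
\end{theorem}

The $\lambda_\psi$ are dual exponential maps. Parts (1) and (2) are \cite[Theorems 12.4 and 12.5]{Ka} for $f_D$. The local term at $2$ there vanishes because $k>2$, and the Euler factors account for the local groups $H^2$ at odd $\ell\in S$.

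For (3), take the integral classes ${}_{c,d}z$ of \cite[(8.1.3)]{Ka} for $f_{D_0}$. Use a fixed symbol $a(A)$ with $A$ a power of $2$ and with nonzero period of the relevant sign, as in \cite[13.11]{Ka}. Take integers $c,d>1$ congruent to $1$ modulo a large power of each prime in $S$. The interpolation formula is then \cite[Theorems 6.6 and 9.7]{Ka}, and $\nu$ is its $(c,d)$-factor. This formula also fixes the normalization of all the $z_D$ by a single period.

\subsection{The index $\mu(D)$}
\begin{lemma}\label{lem:mu}
There are a function $\mu:\cC\to[0,\infty]$ and a constant $C_1$ such that the following hold.

(1) We have $\ord L(D)\ge2\omega(D)+\mu(D)-C_1$ for all $D>1$.

(2) If $\mu(D)<\infty$ and $h(D)=0$, then $z_D(1)\ne0$.

(3) For each integer $B\ge1$ there is an $m$ with the following property. Suppose $\mu(D)\ge B$. Let $e_1,\dots,e_m\equiv1\pmod{24}$ be positive, with $De_1\cdots e_m$ squarefree. Then $\mu(D\prod_{i\in I}e_i)\ge B$ for some nonempty $I$.
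\end{lemma}
\begin{proof}
Take $H$ and $S$ as in Theorem \ref{thm:kato}(3). Consider the cocycles $u$ with values in $T\otimes\chi_{D_0}\otimes\Lambda[H]$ and with $u(c)=0$. By \eqref{eq:relation}, they form the kernel of a matrix $\mathsf M=(\mathsf M_\gamma\mid\mathsf M_\tau)$ over $\Lambda[H]$, where $\mathsf M_\gamma$ has two columns and $\mathsf M_\tau$ is square. Modulo $\pi$ and the augmentation ideal of $H$, the matrix $\mathsf M_\tau$ is diagonal, with nonzero entries $\phi_\ell-1$. So $\det\mathsf M_\tau$ is a unit in the local ring $\Lambda_{(\pi)}[H]$.

Let $v_1$ be the coboundary of a generator of $(T\otimes\chi_{D_0})^{c=1}$. Let $v_2$ be a cocycle vanishing at $c$ that represents twice the class in Theorem \ref{thm:kato}(3). Define
$$\Theta=\frac{\det(v_1(\gamma),v_2(\gamma))}{\nu\det\mathsf M_\tau}\in\Lambda_{(\pi)}[H].$$
A subscript $D$ will denote the image under $\chi_{D_0}\chi_D$. By Cramer's rule,
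\begin{equation}\label{eq:cramer}
v_{1,D}\wedge\nu^{-1}v_{2,D}=\pm\Theta_D\cdot(\text{the vector of signed maximal minors of }\mathsf M_D).
\end{equation}
The left side is unchanged if $\nu^{-1}v_{2,D}$ is replaced by any cocycle that represents $2z_{D,S}$ and vanishes at $c$.

Let $\mathfrak p$ be a maximal ideal of $\Lambda'$. The Euler characteristic formula for the modules $\mathbf V_D/\mathfrak p^n$ shows that $\operatorname{coker}\mathsf M_D$ and $H^2(G_S,\mathbf V_D)$ have the same length at $\mathfrak p$. By \eqref{eq:cramer}, the order of $\Theta_D$ at $\mathfrak p$ is then the difference of the two lengths in Theorem \ref{thm:kato}(2). So $\Theta_D\in\Lambda'$ for every character, and
$$\Theta\in\Lambda'[H]\cap\Lambda_{(\pi)}[H]=\Lambda[H].$$

The order of $\Theta_D$ at $(\pi)$ is the length there of $\ker\mathsf M_D$ modulo $v_{1,D}$ and $v_{2,D}$. Thus the ideal $(\Theta_D)$ does not depend on the presentation. Adding to $S$ a prime $\ell\nmid6D$ multiplies both $z_{D,S}$ and $\det\mathsf M_{\tau,D}$ by $\det(1-\ell^{-1}\phi_\ell)$, up to a unit. So this ideal depends only on $D$, and we may define $\mu(D)=\ord\Theta_D(1)$.

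For (1) and (2), use \eqref{eq:cramer} with $S$ minimal for $D$, and specialize at $\psi=1$. Every entry of $\mathsf M_D(1)$ is divisible by $2$, so the minors are divisible by $2^{2\omega(D)}$. Now contract with $\lambda_1$. This linear form kills $v_{1,D}(1)$, and it is bounded on integral cocycles independently of $D$. The value of $v_{1,D}(1)$ at $\tau_\ell$ for $\ell\mid D$ is twice a primitive vector. The Euler factors at $2$ and $3$ are nonzero and constant on $\cC$. This proves (1). If $h(D)=0$, then $\mathsf M_D(1)$ has full rank, which proves (2).

For (3), choose $H$ to cover all the $D_I=D\prod_{i\in I}e_i$. Since $\Theta(1)\in\cO[H]$, we can write
$$\Theta_{D_I}(1)=\sum_{I'\subset I}2^{|I'|}\theta_{I'},\qquad\theta_{I'}\in\cO.$$
If $m$ is large, Ramsey's theorem gives an $I$ of size $2^B$ such that, for $I'\subset I$ with $|I'|<B$, the residue of $\theta_{I'}$ modulo $2^B$ depends only on $|I'|$. Since $2^B$ divides $2^j\binom{2^B}{j}$ for $j\ge1$, we get $\Theta_{D_I}(1)\equiv\Theta_D(1)\pmod{2^B}$.
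\end{proof}

\subsection{Deletion and contraction}
Put $\alpha(D)=a(D)/2^{\omega(D)}$ for $D>1$ in $\cC$. By \eqref{eq:wald} and Lemma \ref{lem:mu}(1), these numbers are $2$-adically bounded. Rescale the form so that they all lie in $\cO$ and some $\alpha(D^*)$ is a unit. There is then a constant $C_2$ such that
\begin{equation}\label{eq:bounded}
\alpha(D)\not\equiv0\pmod2\quad\Longrightarrow\quad\mu(D)\le C_2.
\end{equation}

\begin{lemma}\label{lem:mod2}
Let $\sum b(n)q^n$ be a holomorphic form of half-integral weight at least $3/2$ on $\Gamma_1(M)$, with algebraic coefficients in $\cO$. All indices below are prime to $M$.

(1) For distinct primes $p_i$, the residue of $b(p_1\cdots p_j)$ modulo $2$ depends only on their Frobenius classes in a fixed number field unramified outside $M\infty$. If $p$ splits completely in this field, then $b(p)\equiv0\pmod2$.

(2) Suppose that the form has a character of order at most $2$, and that $b(n)\equiv0\pmod2$ for all squarefree $n$ with $\omega(n)\ge2$. Then $b(p)\bmod2$ depends only on $p\bmod8$ and the symbols $(p/\ell)$ for odd $\ell\mid M$. Moreover, modulo $2$, we have $b(n)\equiv b(1)$ if $n$ is a square, $b(n)\equiv b(p)$ if $n=p^{4j+1}m^2$ with $p\nmid m$, and $b(n)\equiv0$ otherwise.
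\end{lemma}
\begin{proof}
Multiply by $\theta=\sum_{n\in\Z}q^{n^2}\equiv1\pmod2$. The product has integral weight. At indices prime to $M$, its coefficients are a linear combination of finitely many systems of Hecke eigenvalues. Let $t(\sigma)$ be the tuple of traces of their Galois representations. Then
$$b(p_1\cdots p_j)\equiv\Phi\big(t(\mathrm{Frob}_{p_1})\cdots t(\mathrm{Frob}_{p_j})\big)\pmod2$$
for a linear form $\Phi$. Continuity and $t(1)=2$ give (1).

In (2), the representations have a common determinant $\delta$, with values in $\Z_2^\times$. By Chebotarev's theorem, $\Phi$ is integral on all products of traces, and it is divisible by $2$ on products of two or more. The identity $t(\sigma\tau^2)=t(\tau)t(\sigma\tau)-\delta(\tau)t(\sigma)$ shows that $\Phi(t(\sigma))\bmod2$ depends only on $\sigma$ modulo squares. The last assertion follows from the Hecke recursion.
\end{proof}

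The \emph{configuration} of $D$ has one vertex for each prime factor. It records the types of the vertices and the Legendre symbols between them. By Dirichlet's theorem, every such array that obeys quadratic reciprocity occurs. For vertices $a\ne b$ of a configuration $\Gamma$, let $\Gamma+ab$ be obtained by flipping the symbols between $a$ and $b$. Let $\Gamma/ab$ be obtained by merging $a$ and $b$, multiplying their types and their symbols with each other vertex.

\begin{lemma}\label{lem:graph}
The class of $\alpha(D)$ in $\cO/2$ depends only on the configuration $\Gamma$ of $D$. Denoting it by $\alpha(\Gamma)$, we have
\begin{equation}\label{eq:dc}
\alpha(\Gamma+ab)=\alpha(\Gamma)+\alpha(\Gamma/ab).
\end{equation}
Also $\alpha(\Gamma)=0$ if $\Gamma$ has at least two vertices, one of which has type $1$ and only trivial symbols.
\end{lemma}
\begin{proof}
Fix a squarefree $D_1\ge1$ prime to $6$. Let $\mathcal N$ be the set of $n$ with prescribed nonzero symbols at the primes of $D_1$, and with $D_1n$ in the class of $\cC$ modulo $24$. For a prime $\ell_0\nmid6D_1$, let $\mathcal N_0=\{n\in\mathcal N:(n/\ell_0)=-1\}$. Then
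$$G=2^{-\omega(D_1)-1}\sum_{n\in\mathcal N_0}a(D_1n)q^n$$
is a modular form with character of order at most $2$, whose level is supported on $6D_1\ell_0$. If $n\in\mathcal N_0$ has squarefree part $n_1$, the coefficient of $q^n$ is a multiple of $2^{\omega(n_1)-1}\alpha(D_1n_1)$. So Lemma \ref{lem:mod2}(2) applies, and $\alpha(D_1p)$ is congruent to a constant $\kappa$ for all primes $p\in\mathcal N_0$.

Any two primes of $\mathcal N$ lie in a common $\mathcal N_0$. Hence $\alpha\bmod2$ is unchanged when one prime is replaced without changing the configuration. Any two integers with the same configuration are connected by such replacements, by way of new primes. This proves the first assertion.

Now choose $\ell_0$ with $\ell_0n\equiv3\pmod8$ on $\mathcal N$. Put $G_0=\frac1{48}\sum_{n\in\mathcal N_0}r_3(\ell_0n)q^n$, where $r_3$ counts representations by three squares. For squarefree $n$, the coefficient is half the class number of $\Q(\sqrt{-\ell_0n})$, and the coefficient at $nm^2$ is a multiple of it. By genus theory it is even if $\omega(n)\ge2$. By R\'edei's theorem it is odd if $n$ is prime. Lemma \ref{lem:mod2}(2) gives $G\equiv\kappa G_0\pmod2$.

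Since $\theta^{k-2}\equiv1\pmod4$, we may apply Lemma \ref{lem:mod2}(1) to $\frac12(G-\kappa G_0\theta^{k-2})$. Write $\mathrm{cl}$ for the class number. For $p_1p_2\in\mathcal N_0$, we find that
$$\alpha(D_1p_1p_2)-\tfrac14\kappa\,\mathrm{cl}(-\ell_0p_1p_2)\pmod2$$
depends only on Frobenius classes in a field unramified at $p_1$. We can replace $p_2$ by a prime with the same class but the opposite symbol at $p_1$.

The R\'edei matrix of $-\ell_0p_1p_2$ has zero row and column sums. So the parity of $\frac14\mathrm{cl}(-\ell_0p_1p_2)$ is its principal minor on $\{p_1,p_2\}$. Flipping the symbol changes this minor by the sum of its four entries. That sum is $1$, because $(p_1p_2/\ell_0)=-1$. Hence $\alpha$ changes by $\kappa$, which is \eqref{eq:dc}.

Finally, suppose that $D_1>1$ and $1\in\mathcal N$. Lemma \ref{lem:mod2}(2) applies to $G_1=2^{-\omega(D_1)}\sum_{n\in\mathcal N}a(D_1n)q^n$. It gives $G_1\equiv\alpha(D_1)\vartheta\pmod2$, where $\vartheta=\sum q^{m^2}$ over positive $m$ prime to $6D_1$. Applying Lemma \ref{lem:mod2}(1) to $\frac12(G_1-\alpha(D_1)\vartheta\theta^k)$, we find primes $p\in\mathcal N$ with $\alpha(D_1p)\equiv0\pmod2$.
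\end{proof}

\begin{lemma}\label{lem:finite}
We have $\mu(D)<\infty$ for every $D\in\cC$.
\end{lemma}
\begin{proof}
Let $\mathsf G$ be a graph whose vertices are two vertices $a,b$ of a configuration $\Gamma$ and some new vertices. Form $\Gamma+\mathsf G$ by adding the new vertices with type $1$ and trivial symbols, and then flipping the symbol along each edge. Let $\mathrm{st}$ count spanning trees modulo $2$. Then
\begin{equation}\label{eq:trees}
\alpha(\Gamma+\mathsf G)=\mathrm{st}(\mathsf G/ab)\,\alpha(\Gamma)+\mathrm{st}(\mathsf G)\,\alpha(\Gamma/ab).
\end{equation}
Indeed, both sides obey deletion-contraction along any edge that meets a new vertex. They agree by Lemma \ref{lem:graph} when there is no such edge.

For a nonempty finite set $I$ of integers, let $\mathsf G_I$ have new vertices $x_i,y_i,g_i,h_i$ for $i\in I$. Its edges are
$$h_ia,\ h_ig_i,\ y_ia,\ x_ia,\ x_ib,\ g_ib\quad(i\in I),\qquad x_iy_j,\ x_ig_j,\ g_iy_j\quad(i\le j\text{ in }I).$$
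Spanning trees that use just one edge at $h_i$ cancel in pairs. So in computing $\mathrm{st}$ we may delete $h_i$ and identify $g_i$ with $a$. After we remove the row and column of $a$, the Laplacian modulo $2$ on $b,(x_i),(y_i)$ is
$$\begin{pmatrix}0&\mathbf1^t&0\\ \mathbf1&0&U\\0&U^t&\mathrm{Id}\end{pmatrix},$$
where $U_{ij}=1$ for $i\le j$ and $U_{ij}=0$ otherwise. The last column of $U$ is $\mathbf1$. The matrix-tree theorem therefore gives $\mathrm{st}(\mathsf G_I/ab)=1$ and $\mathrm{st}(\mathsf G_I)=(U^{-1}\mathbf1)^t(U^{-1}\mathbf1)=1$. By \eqref{eq:trees} and \eqref{eq:dc},
\begin{equation}\label{eq:flip}
\alpha(\Gamma+\mathsf G_I)=\alpha(\Gamma+ab)\qquad\text{for every nonempty }I.
\end{equation}

Suppose that $\mu(D)\ge B$ for an integer $B>C_2$. Apply Lemma \ref{lem:mu}(3), where each $e_i$ contains two new primes of the same type as $\ell$ for each $\ell\mid D^*$. We obtain $D'$ with $\mu(D')\ge B$, whose vertices can be merged so as to have the types of $D^*$. By \eqref{eq:dc}, if $\alpha(\Gamma/ab)\ne0$ then $\alpha(\Gamma)$ or $\alpha(\Gamma+ab)$ is nonzero. Undoing the merges one at a time, we find a configuration $\Gamma'$ with $\alpha(\Gamma')\ne0$ that differs from that of $D'$ only by some flips.

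Treat these flips in turn. For a flip $ab$, choose new primes realizing $\mathsf G_{\{1,\dots,m\}}$, and let $e_i$ be the product of the four primes with index $i$. By Lemma \ref{lem:mu}(3), we can attach some $\mathsf G_I$ and keep $\mu\ge B$. At the end we have $D''$ with $\mu(D'')\ge B$. By \eqref{eq:flip}, we also have $\alpha(D'')\equiv\alpha(\Gamma')\not\equiv0\pmod2$. This contradicts \eqref{eq:bounded}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(2)}
Suppose $h(D)=0$. Lemmas \ref{lem:mu} and \ref{lem:finite} give $z_D(1)\ne0$. By \eqref{eq:dims} and Poitou-Tate duality, the vanishing of $h(D)$ makes restriction to $\Q_2$ injective on $H^1(G_S,V_D)$. So $z_D(1)$ is nonzero at $2$. We will show that it is proportional there to $z_{D_0}(1)$. Since $\lambda_1(z_{D_0}(1))\ne0$, this gives $L(D)\ne0$.

Let $(\ ,\ )$ be the local Tate pairing between $H^1(\Q_2,V_D\otimes\psi)$ and $H^1(\Q_2,V_D\otimes\psi^{-1})$. It is symmetric, because the pairing on $V$ is alternating. The two subspaces $H^1_f$ annihilate each other. Global reciprocity and \eqref{eq:dims} give $(z_D(\psi),z_D(\psi^{-1}))=0$, and likewise for $D_0$. The numbers $\Phi(\psi)=(z_D(\psi),z_{D_0}(\psi^{-1}))$ are the specializations of an element $\Phi\in\Lambda'$.

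Take $\psi$ of large order, and put $L_D(\psi)=L(f_D\otimes\psi,k/2)$. The Euler factor at $2$ is trivial, and $L_D(\psi)L_{D_0}(\psi)\ne0$ by Rohrlich's theorem \cite[Theorem 13.5]{Ka}. The local class
$$L_{D_0}(\psi)z_D(\psi)-L_D(\psi)z_{D_0}(\psi)$$
lies in $H^1_f$. Pairing it with the same class for $\psi^{-1}$, we get
$$L_{D_0}(\psi)L_D(\psi^{-1})\Phi(\psi)+L_D(\psi)L_{D_0}(\psi^{-1})\Phi(\psi^{-1})=0.$$
The forms $f_D$ and $f_{D_0}$ have the same root number and the same components at $2$ and $3$. So the root numbers of their twists by $\psi$ have ratio $\psi(D^2/D_0^2)$. The functional equations now give
$$\Phi(\psi)=-\psi(D^2/D_0^2)\,\Phi(\psi^{-1}).$$
This holds for infinitely many $\psi$, so it is an identity in $\Lambda'$. Taking $\psi=1$ gives $\Phi(1)=0$. Thus $z_D(1)$ and $z_{D_0}(1)$ span a totally isotropic subspace of the nondegenerate plane $H^1(\Q_2,V_D)$, and they are proportional. \qed

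\section{On Theorem \ref{thm:eta} and larger exponents}
\subsection{Proof of Theorem \ref{thm:eta}}
Write $g=\sum_nQ_n(-r-1)q^{N(n)}=\sum b(N)q^N$. If $3\nmid r$, this is $\eta(24\tau)^r$, of level $576$. Otherwise it is $\eta(8\tau)^r$, of level $64$. By Yang \cite[Theorems 1 and 2]{Ya}, $g$ is a sum of eigenforms whose Shimura lifts are quadratic twists of newforms of weight $r-1$ and level $6$ or $2$. For $r\le23$ the relevant space is one-dimensional, so $g$ is itself an eigenform.

Let $g_1=\sum b_1(N)q^N$ be a nonzero eigencomponent. Then $b_1(N_1)\ne0$ for some squarefree $N_1$. All the $N(n)$ lie in one square class at each prime dividing the level. By Waldspurger \cite[Th\'eor\`eme 1, Corollaire 2]{Wa81}, the twist corresponding to $N_1$ has nonzero central value, so the twists in this class have root number $+1$. By the same results, for squarefree $N=N(n)$ we have $b_1(N)\ne0$ exactly when the corresponding central value is nonzero. Theorem \ref{thm:goldfeld} now gives $b_1(N)\ne0$ for almost all squarefree $N=N(n)$.

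The form $g_1$ is obtained from $g$ by a polynomial in finitely many $T(p^2)$. So $b_1(N)$ is a linear combination of the $b(Nm^2)$ with $m$ bounded. This proves (2).

Let $r\le23$. The $\lambda_p$ are integers, and they are even by Lemma \ref{lem:lattice}. Define $\sum_jA_{p,j}x^j=(1-\lambda_px+p^{r-2}x^2)^{-1}$, so that $A_{p,j}\equiv j+1\pmod2$. For squarefree $N$ and for $m$ prime to the level, the Hecke relations give
$$b(Nm^2)=b(N)\prod_{p^j\|m}\big(A_{p,j}\pm\tfrac{}{}(N/p)\,p^{(r-3)/2}A_{p,j-1}\big),$$
where $(N/p)$ is the Legendre symbol.

If $p\nmid N$, the factor at $p$ is odd. If $p\mid N$, the factor is $A_{p,j}$. It can vanish only if the two roots of the Hecke polynomial differ by a root of unity other than $1$. Then $\lambda_p^2/p^{r-2}\in\{0,1,2,3\}$, and since $\lambda_p$ is even this forces $\lambda_p=0$. When $\lambda_p=0$, we have $A_{p,j}=0$ exactly for odd $j$, that is, when the exponent $2j+1$ of $p$ in $Nm^2$ is $3$ modulo $4$.

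The integers whose squarefree part lies in a set of density zero again have density zero. This proves (1). \qed

\subsection{The case $r\ge25$}
We do not know how to take $M=1$ in Theorem \ref{thm:eta}(2). The argument above shows that every eigencomponent of $\eta^r$ has almost all of its coefficients at squarefree $N(n)$ nonzero. It does not exclude cancellation between different components.

\end{document}
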